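\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Td}{\mathbb T^d}
\newcommand{\dt}{\partial_t}
\newcommand{\eps}{\epsilon}
\newcommand{\bx}{\mathbf X}
\newcommand{\bg}{\mathbf g}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pf}{\noindent{\it Proof: }}
\newcommand{\qed}{\hfill$\Box$\medskip}
\title{On the optimal time regularity of the potential\\ in the polar factorization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the convex potential $\Phi$ in the polar factorization of a map that is Lipschitz in time, with no assumption on the image measure. In every dimension $\dt\Phi$ is exponentially integrable and $\Phi$ is log-Lipschitz in time for the uniform norm. Both bounds are optimal in dimension three and higher, even for bounded densities. In the plane $\dt\Phi$ is bounded. More generally, we find all the exponents $p$ for which the potential is a Lipschitz function, in $L^p$, of the image measure in the distance $W_p$.
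\end{abstract}

\section{Introduction}

\subsubsection*{Polar factorization and convex potentials}
Let $\Omega\subset\R^d$ be bounded, open and convex, with normalized Lebesgue measure $da$. By the theorems of Brenier \cite{Br} and McCann \cite{Mc}, to each probability measure $\rho$ on $\R^d$ with finite first moment corresponds a unique convex function $\Phi$ on $\Omega$ such that
\begin{equation}\label{defPhi}
\nabla\Phi\#da=\rho,\qquad \int_\Omega\Phi\,da=0 .
\end{equation}
We call $\Phi$ the potential of $\rho$, and we write $\Psi(y)=\sup_{x\in\Omega}\{x\cdot y-\Phi(x)\}$. If $\rho=\bx\#da$ is absolutely continuous, then $\bx=\nabla\Phi\circ\bg$ with $\bg$ measure preserving, and this is the polar factorization of $\bx$. For other $\rho$ the map $\bg$ may fail to exist, but $\Phi$ is still defined.

\subsubsection*{Dependence on time}
Let $\bx$ now depend on $t$ in an open interval $I$, with
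\begin{equation}\label{H}
\|\bx\|_{L^\infty(I\times\Omega)}\le R,\qquad \|\dt\bx\|_{L^\infty(I\times\Omega)}\le L ,
\end{equation}
and let $\Phi(t)$ be the potential of $\rho(t)=\bx(t)\#da$. Assuming in addition that $\rho$ has a bounded density, Loeper \cite[Theorem 2.1]{Lo} proved that $\dt\nabla\Phi$ is a bounded measure, and deduced that
\[
\dt\Phi\in L^\infty(I;L^{d/(d-1)}(\Omega)),\qquad \Phi\in C^\alpha(I;C^0(\bar\Omega))\ \text{ for some }\alpha>0 .
\]
We give the optimal form of these two conclusions, and we remove the assumption on $\rho$. The best one could hope for is that $\dt\Phi$ is bounded. We show that this is true when $d=2$, and false by exactly one logarithm when $d\ge3$.

\subsection{Heuristics}
Suppose that all the data are smooth and that $\dt\rho+\nabla\cdot(\rho v)=0$. Put $A=(D^2\Phi)^{-1}$ and $V=v(\nabla\Phi)$. Then $u=\dt\Phi$ solves the linearized Monge-Amp\`ere equation $\nabla\cdot(A(\nabla u-V))=0$ with the natural boundary condition. If $g$ solves the Neumann problem $-\nabla\cdot(A\nabla g)=f$, we obtain
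\[
\int uf\,da=\int V\cdot w\,da,\qquad w=A\nabla g .
\]
So we must bound the flux $w$ in terms of $f$, without any ellipticity bound on $A$. An $L^2$ bound is known. An $L^1$ bound would say that $\dt\Phi$ is bounded. We prove a weak $L^1$ bound, by means of an obstacle problem, which does not see the ellipticity of $A$.

In the plane, a partial Legendre transform leads instead to an equation of the form $U_{ss}+b\,U_{cc}=V$ with $u=U_s$. A maximum principle in doubled variables bounds $U_s$ whatever the coefficient $b>0$. In higher dimension $\Phi$ may be affine along a segment. The flux can then move back and forth along the segment at each dyadic distance from it, and these contributions add up.

\section{Results}
\subsubsection*{Notations}
The diameter of $\Omega$ is denoted by $\ell$. The norms $\|\cdot\|_p$ and the mean value $\bar f$ refer to $da$. We write $W_p$, $1\le p\le\infty$, for the Wasserstein distances, so that $W_p(\rho(t),\rho(s))\le\|\bx(t)-\bx(s)\|_p$. The potentials of two measures $\rho_0,\rho_1$ are $\Phi_0,\Phi_1$, with Legendre transforms $\Psi_0,\Psi_1$. Note that $\|\Psi_1-\Psi_0\|_{L^\infty(\R^d)}=\|\Phi_1-\Phi_0\|_\infty$, so our uniform estimates also hold for $\Psi$. In the next two theorems $C$ is an absolute constant.

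\begin{theo}\label{main1}
Let $d\ge1$ and let $\Omega$ be bounded, open and convex.
\begin{enumerate}
\item If $2\le p<\infty$ and $\rho_0,\rho_1$ have finite moments of order $p$, then
\[
\|\Phi_1-\Phi_0\|_p\le C\,p\,\ell\,W_p(\rho_0,\rho_1).
\]
\item If $\rho_0,\rho_1$ are supported in $\bar B_R$ and $W=W_\infty(\rho_0,\rho_1)>0$, then
\[
\|\Phi_1-\Phi_0\|_\infty\le C\,d\,\ell\,W\log(e+R/W).
\]
\item If $\bx$ satisfies (\ref{H}), then for all $s\neq t$ in $I$
\[
\|\Phi(t)-\Phi(s)\|_\infty\le C\,d\,\ell L\,|t-s|\log\Big(e+\frac{R}{L|t-s|}\Big),
\]
and for a.e. $t\in I$
\[
\int_\Omega\exp\Big(\frac{|\dt\Phi(t)|}{C\ell L}\Big)\,da\le2 .
\]
\end{enumerate}
\end{theo}

\begin{theo}\label{main2}
Let $d=2$ and let $\Omega$ be bounded, open and convex.
\begin{enumerate}
\item If $\rho_0,\rho_1$ are compactly supported, then
\[
\osc_\Omega(\Phi_1-\Phi_0)\le2\ell\,W_\infty(\rho_0,\rho_1).
\]
In particular (\ref{H}) implies $|\dt\Phi|\le2\ell L$ and $|\dt\Psi|\le2\ell L$.
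\item If $1<p\le2$ and $\rho_0,\rho_1$ have finite moments of order $p$, then
\[
\|\Phi_1-\Phi_0\|_p\le \frac{C\ell}{p-1}\,W_p(\rho_0,\rho_1).
\]
\end{enumerate}
\end{theo}
{\it Remark:} Under (\ref{H}), $\dt\Phi$ need not be continuous, see Example 1 in \cite[Section 8]{Lo}.

\medskip
On the torus $\Td=\R^d/\mathbb Z^d$, the potential of $\rho$ is the convex function $\Phi$ such that $\Phi-|x|^2/2$ is periodic with mean zero and $\nabla\Phi\#dx=\rho$, see \cite{Co}.

\begin{theo}\label{mainper}
Theorem \ref{main1} holds for arbitrary probability measures on $\Td$, with $\ell$ and $R$ replaced by constants that depend only on $d$.
\end{theo}

The next theorem shows that the estimates on convex domains are optimal.

\begin{theo}\label{sharp}
\begin{enumerate}
\item Let $d\ge3$ and let $\Omega$ be any bounded convex domain with smooth boundary. There are $c>0$ and a map $\bx$ satisfying (\ref{H}) on $I=(-1,1)$ with the following properties. Each $\rho(t)$ has a density, with values in $[c,1/c]$ on an open set and zero elsewhere, and
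\[
\limsup_{t\to0^+}\frac{\|\Phi(t)-\Phi(0)\|_\infty}{t\log(1/t)}\ge c,\qquad
\|\dt\Phi\|_{L^\infty(I;L^p)}\ge c\,p\quad(2\le p<\infty).
\]
\item Let $d\ge3$ and $1\le p<2$, or let $d=2$ and $p=1$. There is a box $\Omega$ for which $\|\Phi_1-\Phi_0\|_p/W_p(\rho_0,\rho_1)$ is unbounded among measures supported in a fixed ball.
\end{enumerate}
\end{theo}

When $d=1$ one has $\|\Phi_1'-\Phi_0'\|_p=W_p(\rho_0,\rho_1)$. We therefore obtain a complete list.

\begin{cor}\label{list}
An estimate $\|\Phi_1-\Phi_0\|_p\le C(\Omega,p)\,W_p(\rho_0,\rho_1)$ holds for all bounded convex $\Omega\subset\R^d$ and all compactly supported $\rho_0,\rho_1$ if and only if
\[
d=1,\ 1\le p\le\infty;\qquad d=2,\ 1<p\le\infty;\qquad\text{or}\qquad d\ge3,\ 2\le p<\infty .
\]
\end{cor}

\begin{cor}\label{maps}
For $(d,p)$ in this list and $\rho_0,\rho_1$ supported in $\bar B_R$,
\[
\|\nabla\Phi_1-\nabla\Phi_0\|_2\le C(\Omega,R,p)\,W_p(\rho_0,\rho_1)^{\frac{p}{2p+2}},
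\]
where the exponent is $1/2$ if $p=\infty$. For $d\ge2$ the exponent is optimal.
\end{cor}
{\it Remark:} For $d\ge3$ and $p=\infty$ our proof gives the exponent $1/2$ only up to a logarithm. We do not know whether that logarithm is needed for the gradients.

\subsection{Related results}
\subsubsection*{The linearized Monge-Amp\`ere equation}
Loeper also proved that $\dt\Psi$ is locally H\"older continuous in space when $\rho$ is close to a constant, and that so is $\dt\Phi$ if moreover the support of $\rho$ is convex \cite[Theorem 2.2]{Lo}. Le \cite{Le} replaced closeness to a constant by two-sided bounds when $d=2$. Cui, Gu, Le, Wang and Zhou \cite{CGLWZ} recently proved the underlying H\"older estimate in all dimensions, and applied it on the torus. Sobolev estimates under two-sided bounds are in \cite{ACDF}. These works rest on the geometry of the sections of the potential, which is not available for general $\rho$. Theorem \ref{sharp} shows that, for $d\ge3$, two-sided bounds on a non-convex support do not even make $\dt\Phi$ bounded.

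\subsubsection*{Stability of optimal transport}
For general measures, Delalande and M\'erigot \cite{DM} bounded $\|\Phi_1-\Phi_0\|_2$ by $W_1^{1/2}$. The linear bound by $W_2$, which is the case $p=2$ of Theorem \ref{main1}, was conjectured by Letrouit and proved by OpenAI \cite[Proposition 5.1]{OAI} and by Letrouit and Manole \cite[Theorem 1.4]{LM}; see also \cite{Ru,HZ}. Under (\ref{H}) it gives $\dt\Phi\in L^\infty(I;L^2)$, and by interpolation the H\"older exponent $2/(d+2)$ in time for the uniform norm. To our knowledge these were the best bounds without assumptions on $\rho$. The case $p=2$ of Corollary \ref{maps} is the main result of \cite{OAI}, and M\'erigot \cite{Me} obtained the sharp exponent $1/4$ for $W_1$.

\subsubsection*{Methods}
The duality of Section \ref{approx} and the $L^2$ bound of Lemma \ref{L2} are known: see \cite{LM,HZ}, where they come from a Bochner formula. The use of an obstacle problem to prove a weak $L^1$ bound is taken from the work of Ouyang, Spector and Stockdale \cite{OSS} on Riesz transforms. The partial Legendre transform was applied to the linearized equation, under two-sided bounds, by Wang \cite{Wa}. Gradient bounds by doubling one variable go back to Kruzhkov \cite{Kr}. Our first counter-example is a modulation of Pogorelov's singular solution.

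\section{Some preliminary results}
We say that $(\Omega,\Phi)$ is a {\it regular pair} if $\Omega$ is smooth and uniformly convex, $\Phi\in C^\infty(\bar\Omega)$, and $D^2\Phi>0$ on $\bar\Omega$.

\begin{theo}\label{smooth}
Let $\Omega$ be smooth and uniformly convex and let $B$ be a ball. Let $\rho(t)$ be probability densities on $B$, smooth and positive on $[0,1]\times\bar B$. Then $(\Omega,\Phi(t))$ is a regular pair, $\nabla\Phi(t)$ is a diffeomorphism of $\bar\Omega$ onto $\bar B$, and $t\mapsto\Phi(t)$ is $C^1$ with values in $C^1(\bar\Omega)$.
\end{theo}
The regularity in space is due to Caffarelli \cite{Ca} and Urbas \cite{U}. The dependence on $t$ comes from the implicit function theorem, see \cite[Proposition 4.1]{Lo} and its proof.

\begin{theo}\label{plane}
A convex Aleksandrov solution of $\det D^2\Psi=f$ in $\R^2$, with $f$ smooth and positive, is smooth.
\end{theo}
This combines Aleksandrov's theorem on strict convexity in the plane with interior regularity, see \cite{Fi}.

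\begin{lemma}\label{stab}
If $\rho_n\to\rho$ weakly with bounded first moments, the potentials converge locally uniformly in $\Omega$. The same holds if the supports are uniformly bounded and the potentials are taken on convex domains $\Omega_n$ that increase to $\Omega$.
\end{lemma}
\pf The potentials are convex. They are bounded in $W^{1,1}(\Omega)$ in the first case, and equi-Lipschitz in the second. Along a subsequence they converge locally uniformly and in $L^1$, and their gradients converge a.e. The limit satisfies (\ref{defPhi}), which determines it. \qed

\section{Approximation by smooth functions}\label{approx}
Let $(\Omega,\Phi)$ be a regular pair and let $A=(D^2\Phi)^{-1}$. For $f\in L^2(\Omega)$ we define $Tf=A\nabla g$, where $g\in H^1(\Omega)$ solves
\begin{equation}\label{neumann}
\int A\nabla g\cdot\nabla\varphi\,da=\int(f-\bar f)\,\varphi\,da\qquad\text{for all }\varphi\in H^1(\Omega).
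\end{equation}
If $f$ is smooth with $\bar f=0$, then $w=Tf$ is smooth on $\bar\Omega$, and
\begin{equation}\label{flux}
\nabla\cdot w=-f,\qquad w\cdot n=0\text{ on }\partial\Omega,\qquad Dw\text{ has real eigenvalues}.
\end{equation}
For the last property, differentiate $D^2\Phi\,w=\nabla g$. The matrix $D^2\Phi\,Dw=D^2g-D^3\Phi[w]$ is symmetric, so $Dw$ is similar to a symmetric matrix.

\begin{prop}\label{reduc}
Let $\Omega$ be bounded, open and convex, let $1<p<\infty$ and $q=p/(p-1)$. Suppose that $\|Tf\|_q\le K\|f\|_q$ for all smooth $f$ and all regular pairs whose domain lies in $\Omega$. Then $\|\Phi_1-\Phi_0\|_p\le KW_p(\rho_0,\rho_1)$ for all $\rho_0,\rho_1$ with finite moments of order $p$.
\end{prop}
\pf Let $Z_0,Z_1$ be random vectors with laws $\rho_0,\rho_1$. We prove that $\|\Phi_1-\Phi_0\|_p^p\le K^p\,\mathbb E|Z_1-Z_0|^p$. By Lemma \ref{stab} and Fatou's lemma we may assume first that $Z_0,Z_1$ are bounded (replace both by $0$ where $|Z_0|+|Z_1|$ is large), and then that $\Omega$ is smooth and uniformly convex.

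Let $Z_t=(1-t)Z_0+tZ_1$, let $k_\eps$ be a standard mollifier, and let $B$ be a large ball. On $\bar B$ set
\[
\rho^\eps(t,y)=(1-\eps)\,\mathbb E\,k_\eps(y-Z_t)+\frac{\eps}{|B|},\qquad
\rho^\eps v=(1-\eps)\,\mathbb E\big[(Z_1-Z_0)k_\eps(y-Z_t)\big].
\]
Then $v$ is compactly supported in $B$ and $\dt\rho^\eps+\nabla\cdot(\rho^\eps v)=0$. By Jensen's inequality, $\int|v|^p\rho^\eps\le\mathbb E|Z_1-Z_0|^p$.

Theorem \ref{smooth} applies to the potential $\Phi$ of $\rho^\eps(t)$. Put $u=\dt\Phi$ and $V=v(\nabla\Phi)$. For $\varphi\in C^\infty(\bar B)$ we differentiate the identity $\int\varphi(\nabla\Phi)\,da=\int\varphi\rho^\eps$ and get
\[
\int\nabla\varphi(\nabla\Phi)\cdot(\nabla u-V)\,da=0 .
\]
Given a smooth $f$, take $\varphi=g\circ(\nabla\Phi)^{-1}$ with $g$ as in (\ref{neumann}), so that $\nabla\varphi(\nabla\Phi)=Tf$. Since $\bar u=0$,
\[
\int uf\,da=\int Tf\cdot\nabla u\,da=\int Tf\cdot V\,da\le K\|f\|_q\|V\|_p .
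\]
Hence $\|\dt\Phi\|_p^p\le K^p\,\mathbb E|Z_1-Z_0|^p$. We integrate over $t\in[0,1]$ and let $\eps\to0$, using Lemma \ref{stab} again. \qed

\section{Proof of Theorem \ref{main1}}\label{proof1}
\subsection{Bounds on the flux}
In this subsection $(\Omega,\Phi)$ is a regular pair. We include a proof of the known $L^2$ bound, because the inequality (\ref{bochner}) will be needed again on the torus.

\begin{lemma}\label{L2}
For $f\in L^2(\Omega)$ we have $\|Tf\|_2\le2\ell\|f\|_2$.
\end{lemma}
\pf We may take $f$ smooth with $\bar f=0$. Let $w=Tf$, let $\eta\ge0$ be smooth, and let $Z=\eta\,(w\,\nabla\cdot w-Dw\,w)+(\nabla\eta\cdot w)\,w$. A direct computation gives
\[
\nabla\cdot Z=\eta\big(f^2-\tr(Dw\,Dw)\big)-2f\,\nabla\eta\cdot w+w\cdot D^2\eta\,w .
\]
On $\partial\Omega$, differentiating $w\cdot n=0$ along $w$ gives $Z\cdot n=\eta\,w\cdot Dn\,w$, which is non-negative by convexity. By (\ref{flux}), $\tr(Dw\,Dw)\ge0$. Therefore
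\begin{equation}\label{bochner}
-\int w\cdot D^2\eta\,w\,da\le\int\big(\eta f^2-2f\,\nabla\eta\cdot w\big)\,da .
\end{equation}
Place the origin in $\Omega$ and take $\eta=(\ell^2-|x|^2)/2$. Since $2f\,x\cdot w\le2|x|^2f^2+|w|^2/2$, we obtain $\int|w|^2\le\int(\ell^2+3|x|^2)f^2$. \qed

\begin{prop}\label{weak}
For $f\in L^2(\Omega)$ and $\sigma>0$ we have $da(\{|Tf|>\sigma\})\le8\ell\|f\|_1/\sigma$.
\end{prop}
\pf It is enough to treat $f\ge0$, with the constant $4$. Put $\lambda=\sigma/2\ell$. If $\lambda\le\bar f$, the bound is trivial because $da$ is a probability measure. Otherwise consider, on $H^1(\Omega)$,
\[
J(h)=\frac12\int A\nabla h\cdot\nabla h\,da+\int(\lambda h^+-fh)\,da .
\]
We have $J(h^+)\le J(h)$. For $h\ge0$ the last integral equals $(\lambda-\bar f)\bar h-\int f(h-\bar h)\,da$, so $J$ is coercive on such functions by Poincar\'e's inequality. Hence $J$ has a minimizer $h\ge0$.

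The Euler-Lagrange equation provides a function $b$, with $0\le b\le\lambda$ and $b=\lambda$ on $\{h>0\}$, such that
\[
\int A\nabla h\cdot\nabla\varphi\,da=\int(f-b)\varphi\,da\qquad\text{for all }\varphi\in H^1(\Omega).
\]
Taking $\varphi=1$ gives $\bar b=\bar f$. Thus $da(\{h>0\})\le\bar f/\lambda$, $\|b\|_2^2\le\lambda\bar f$, and $Tf=Tb+A\nabla h$. Now $\nabla h=0$ a.e. on $\{h=0\}$, so $Tf=Tb$ a.e. on that set. By Lemma \ref{L2},
\[
da(\{|Tf|>\sigma\})\le\frac{\bar f}{\lambda}+\frac{4\ell^2\lambda\bar f}{\sigma^2}=\frac{4\ell\bar f}{\sigma}.
\]
\qed

\begin{prop}\label{Lq}
For $1<q\le2$ and $f\in L^2(\Omega)$ we have $\|Tf\|_q\le C\ell\,(q-1)^{-1}\|f\|_q$, with $C$ absolute.
\end{prop}
\pf We split $f$ at the height $\sigma/\ell$ and apply the two previous bounds:
\[
da(\{|Tf|>\sigma\})\le\frac{16\ell}{\sigma}\int_{|f|>\sigma/\ell}|f|\,da+\frac{16\ell^2}{\sigma^2}\int_{|f|\le\sigma/\ell}f^2\,da .
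\]
Integration against $q\sigma^{q-1}d\sigma$ yields
\[
\|Tf\|_q^q\le16\,q\,\ell^q\Big(\frac1{q-1}+\frac1{2-q}\Big)\|f\|_q^q .
\]
This proves the claim for $q\le3/2$. The Riesz-Thorin theorem between $3/2$ and $2$ gives the remaining range. \qed

\subsection{Proof of Theorem \ref{main1}}
Point 1 follows from Propositions \ref{reduc} and \ref{Lq}, since $1/(q-1)=p-1$.

For point 2, let $u=\Phi_1-\Phi_0$. This function is $2R$-Lipschitz with mean zero, so $M=\|u\|_\infty\le2R\ell$. We may assume $M\ge\ell W$. Choose $x_0\in\bar\Omega$ with $|u(x_0)|=M$, and let $\theta=M/(4R\ell)$. The set $x_0+\theta(\Omega-x_0)\subset\Omega$ has measure $\theta^d$, and $|u|\ge M/2$ on it. By point 1,
\[
M/2\le\theta^{-d/p}\|u\|_p\le(4R/W)^{d/p}\,Cp\,\ell W .
\]
Since $W\le2R$, we can take $p=2+d\log(4R/W)$, and point 2 follows.

The first bound of point 3 follows from point 2, because $W\log(e+R/W)$ increases with $W$. By point 1, $t\mapsto\Phi(t)$ is Lipschitz with values in $L^p$ for $2\le p<\infty$. So for a.e. $t$ we have $\|\dt\Phi(t)\|_p\le Cp\,\ell L$ for all integers $p\ge1$. We conclude by expanding the exponential and using $p^p\le e^pp!$. \qed

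\section{Proof of Theorem \ref{main2}}
Here $d=2$, and $(\alpha,\beta)$ denotes the projection of $\Omega$ on the first axis.

\subsection{The uniform bound}
We move one coordinate at a time.

\begin{prop}\label{horiz}
Let $Z_0,Z_1$ be bounded random vectors in $\R^2$ with laws $\rho_0,\rho_1$. Suppose that they have the same second coordinate and that $|Z_1-Z_0|\le\eps$. Then $\osc_\Omega(\Phi_1-\Phi_0)\le(\beta-\alpha)\,\eps$.
\end{prop}
Admit this for a moment. Given an optimal coupling for $W_\infty$, we insert between $Z_0$ and $Z_1$ the vector formed by the first coordinate of $Z_1$ and the second coordinate of $Z_0$. Two applications of the proposition, the second with the axes exchanged, give point 1 of Theorem \ref{main2}.

\medskip\noindent{\it Proof of Proposition \ref{horiz}:}

{\it Regularization.} We add the same small independent Gaussian vector to $Z_0$ and $Z_1$. By Lemma \ref{stab} it is enough to prove the estimate for the new measures. These have smooth positive densities and finite moments of all orders, so $\Phi_i\in C^0(\bar\Omega)$ by Morrey's inequality. For a Borel set $E$ we have $\partial\Psi_i(E)\subset\bar\Omega$ by convexity of $\Omega$, hence
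\[
|\partial\Psi_i(E)|=|\{x\in\Omega:\nabla\Phi_i(x)\in E\}|=|\Omega|\,\rho_i(E).
\]
By Theorem \ref{plane}, $\Psi_i$ is smooth and $\det D^2\Psi_i=|\Omega|\rho_i$ on $\R^2$.

Let $F_i(y,c)=\int_{-\infty}^y\rho_i(z,c)\,dz$. These functions are continuous, and strictly increasing in $y$. The coupling gives
\begin{equation}\label{shift}
F_1(y,c)\le F_0(y+\eps,c),\qquad F_0(y,c)\le F_1(y+\eps,c).
\end{equation}
In particular $F_0(\infty,c)=F_1(\infty,c)$.

{\it Partial Legendre transform.} The function $\Psi_i$ is at bounded distance from the support function of $\Omega$. So $\partial_1\Psi_i(\cdot,c)$ is an increasing diffeomorphism of $\R$ onto $(\alpha,\beta)$. Let $Y_i(\cdot,c)$ be its inverse, and let
\[
\Theta_i(s,c)=\sup_{y\in\R}\{sy-\Psi_i(y,c)\},\qquad \alpha<s<\beta .
\]
Legendre transforms preserve uniform distances, so $\|\Theta_1-\Theta_0\|_\infty=\|\Phi_1-\Phi_0\|_\infty<\infty$. Moreover $\partial_s\Theta_i=Y_i$, the derivative $\partial_c\Theta_i=-\partial_2\Psi_i(Y_i,c)$ is bounded, and
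\[
\partial_c^2\Theta_i=-\frac{\det D^2\Psi_i}{\partial_1^2\Psi_i}(Y_i,c)=-|\Omega|\,\rho_i(Y_i,c)\,\partial_sY_i .
\]
Define on $[\alpha,\beta]\times\R$ the bounded Lipschitz function
\[
U(s,c)=\int_\alpha^s(\Theta_1-\Theta_0)(s',c)\,ds' .
\]
Since $\partial_c^2\Theta_i$ has a sign, Tonelli's theorem shows that $U(s,\cdot)$ is $C^2$, and we find
\[
U_{ss}=Y_1-Y_0,\qquad U_{cc}=|\Omega|\,\big[F_0(Y_0,c)-F_1(Y_1,c)\big].
\]
At $s=\beta$ the second formula holds with $Y_i=+\infty$. Thus $U(\beta,\cdot)$ is affine and bounded, hence constant. After adding a constant to $\Phi_1$ we have $U(\alpha,\cdot)=U(\beta,\cdot)=0$. For $\alpha<s<\beta$, (\ref{shift}) and the strict monotonicity of $F_i$ give
\begin{equation}\label{signs}
U_{ss}<-\eps\ \Longrightarrow\ U_{cc}>0,\qquad\qquad U_{ss}>\eps\ \Longrightarrow\ U_{cc}<0 .
\end{equation}

{\it Doubling the variable.} Fix $\eps'>\eps$, let $\omega(r)=\eps' r(\beta-\alpha-r)/2$, and set
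\[
m(c)=\max_{s,s'\in[\alpha,\beta]}\big\{U(s,c)-U(s',c)-\omega(|s-s'|)\big\}.
\]
The function $m$ is continuous, bounded and non-negative. Suppose that $m(c_0)>0$, with the maximum attained at $(s,s')$. Then $s\ne s'$, and at least one of the two points is interior.

If $s$ is interior, then $U_{ss}(s,c_0)\le\omega''=-\eps'$, so $U_{cc}(s,c_0)>0$ by (\ref{signs}). If $s'$ is interior, then $U_{ss}(s',c_0)\ge\eps'$, so $U_{cc}(s',c_0)<0$. At an end point $U_{cc}=0$. In all cases the $C^2$ function $c\mapsto U(s,c)-U(s',c)-\omega(|s-s'|)$ touches $m$ from below at $c_0$, with a positive second derivative there.

At a point where $m$ vanishes, the constant $0$ touches $m$ from below. So at every point $m$ is touched from below by a $C^2$ function with non-negative second derivative, and $m$ is convex. Being bounded on $\R$, it is constant. A constant cannot be touched from below by a function with positive second derivative, so $m\equiv0$.

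Letting $s'\to s$ and $\eps'\to\eps$, we obtain $|\Theta_1-\Theta_0|=|U_s|\le\eps(\beta-\alpha)/2$. The same bound then holds for $|\Phi_1-\Phi_0|$. \qed

\subsection{The range $1<p\le2$}
Point 2 follows from Proposition \ref{reduc} and the next bound.

\begin{prop}
For a regular pair in the plane, $2\le q<\infty$ and $f$ smooth, we have $\|Tf\|_q\le4q\ell\|f\|_q$.
\end{prop}
\pf Let $\bar f=0$ and $w=Tf$. By symmetry, and since $\|f-\bar f\|_q\le2\|f\|_q$ in general, it is enough to show that $\|w_1\|_q\le q\ell\|f\|_q$. Let $\eta(x_1)=(x_1-\alpha)(\beta-x_1)/2$, and consider the form
\[
\xi=q\,\eta\,|w_1|^{q-2}w_1\,dw_2+\eta'\,|w_1|^q\,dx_2 .
\]
On the one hand, since $\eta''=-1$ and $\nabla\cdot w=-f$,
\[
d\xi=\big[q(q-1)\eta|w_1|^{q-2}\det Dw-q\,\eta'|w_1|^{q-2}w_1f-|w_1|^q\big]\,dx_1\wedge dx_2 .
\]
On the other hand,
\begin{align*}
\xi-d\big(\eta|w_1|^{q-2}w_1w_2\big)={}&(q-1)\,\eta\,|w_1|^{q-2}(w_1\,dw_2-w_2\,dw_1)\\
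&+\eta'\,|w_1|^{q-2}w_1\,(w_1\,dx_2-w_2\,dx_1).
\end{align*}
Along $\partial\Omega$ the field $w$ is tangent. So the last term vanishes there, and $w_1\,dw_2-w_2\,dw_1$ equals $|w|^2$ times the curvature times the element of length. By Stokes' formula, $\int_\Omega d\xi\ge0$.

The eigenvalues of $Dw$ are real, so $\det Dw\le f^2/4$. Also $\eta\le\ell^2/8$ and $|\eta'|\le\ell/2$. With $G=q\ell\|f\|_q$, H\"older's inequality now gives $\|w_1\|_q^2\le G^2/32+G\|w_1\|_q/2$. Hence $\|w_1\|_q\le G$. \qed

\subsection{Proof of Corollary \ref{maps}}
We return to arbitrary dimension and adapt the interpolation argument of \cite{DM}. Let $u=\Phi_1-\Phi_0$, let $J$ be a chord of $\Omega$ parallel to a coordinate axis, and let $m=\min\{\sup_J|u|,\,4R|J|\}$. On $J$ we have $|u'|\le2R$, and the measure $u''$ has mass at most $4R$. Integrating by parts, or using the trivial bound $4R^2|J|$, we get $\int_J|u'|^2\le8Rm$.

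Also $|u|\ge m/2$ on an interval of length $m/4R$, so $m^{p+1}\le2^{p+2}R\int_J|u|^p$. Integration over the chords and H\"older's inequality give
\[
\|\nabla u\|_2^2\le C(\Omega,R)\,\|u\|_p^{p/(p+1)},
\]
and the case $p=\infty$ is immediate. This proves the estimate.

Optimality follows from three atoms, as in \cite{OAI}. On $(-1,1)^d$ take the two functions $\max\{|x_2|,\ \theta\pm\theta x_1/2\}$. The image measures differ by moving an atom of mass $\theta$ over a distance $\theta$, so $W_p\le\theta^{1+1/p}$. The gradients differ by at least $1$ on a set of measure comparable to $\theta$. \qed

\section{The periodic case: proof of Theorem \ref{mainper}}
Smooth positive densities on $\Td$ have smooth potentials \cite[Theorem 7.1]{Lo}. These are $C^1$ in time by the implicit function theorem, because the linearized operator is invertible on periodic functions of mean zero. Lemma \ref{stab} and Proposition \ref{reduc} therefore carry over, with $Z_t$ moving along minimizing geodesics, $B$ replaced by $\Td$, and periodic functions in (\ref{neumann}).

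Section \ref{proof1} uses only the $L^2$ bound on $T$ and a Lipschitz bound on the potentials. The function $P=\Phi-|x|^2/2$ is periodic with $D^2P\ge-\mathrm{Id}$, so $|\partial_iP|\le1$. It remains to prove that $\|Tf\|_2\le C(d)\|f\|_2$.

The torus carries no concave weight, so we use the potential itself. Let $\bar f=0$ and $w=Tf=A\nabla g$. Inequality (\ref{bochner}) with $\eta=P-\min P$ reads
\[
\int|w|^2\le\int w\cdot D^2\Phi\,w+\int\big(\eta f^2-2f\,\nabla P\cdot w\big).
\]
The first term on the right is $E=\int A\nabla g\cdot\nabla g=\int f(g-\bar g)$. On the cube $Q=(0,1)^d$, the Brascamp-Lieb inequality \cite{BL} states that
\[
\min_{k\in\R}\int_Q(g-k)^2e^{-\Phi}\le\int_QA\nabla g\cdot\nabla g\;e^{-\Phi}.
\]
Since $\osc_Q\Phi\le C(d)$, this gives $\|g-\bar g\|_2^2\le C(d)E$, hence $E\le C(d)\|f\|_2^2$. As $\eta$ and $|\nabla P|$ are bounded by $C(d)$, the $L^2$ bound follows. \qed

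\section{Counter-examples}
The three examples below prove Theorem \ref{sharp}.

\medskip\noindent{\bf Example 1:} the logarithm is needed when $d\ge3$.

Write $x=(s,x')$, $r=|x'|$ and $\tau=\log r$, with unit vectors $e_s,e_r$. After a translation and a dilation, the axis $\{r=0\}$ meets $\Omega$ along $-1<s<1$. For $r\le r_0<1$ the domain is then given by $h_-(x')<s<h_+(x')$, with $h_\pm$ smooth. The function $k=(h_+-s)(s-h_-)$ satisfies
\[
k=1-s^2+O(r),\qquad k_s=-2s+O(r),\qquad k_r=O(1).
\]

{\it The potential.} Let $\gamma=2-2/d\in(1,2)$ and
\[
\Phi=r^\gamma\Big(F(s)+\delta s\,\frac{\gamma\cos\tau+\sin\tau}{1+\gamma^2}\Big),\qquad F(s)=1+\eps_0s^2 .
\]
Then $\Phi_r=r^{\gamma-1}S$, where $S=\gamma F+\delta s\cos\tau$. Let $\Lambda=\mathrm{diag}(1,r^{-1},\dots,r^{-1})$, and write $D^2\Phi=r^\gamma\Lambda M\Lambda$ in a cylindrical frame. For $\delta=0$,
\[
M=\begin{pmatrix}F''&\gamma F'\\ \gamma F'&\gamma(\gamma-1)F\end{pmatrix}\oplus\gamma F\,\mathrm{Id}_{d-2}.
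\]
This matrix is positive definite on $\bar\Omega$ if $\eps_0>0$ is small, and $\delta$ changes it by $O(\delta)$ uniformly. We fix $\eps_0$ and then $\delta>0$ so that $M$ is comparable to the identity. Then $\Phi$ is $C^1$ and convex. Off the axis, $\det D^2\Phi$ is comparable to $r^{d\gamma-2(d-1)}=1$.

{\it The flow.} Let $N$ be a large integer and $r_N=r_0e^{-N-2}$. All the constants below are independent of $N$. Take a smooth cut-off $\chi(\tau)$, supported in $(\log r_N,\log r_0)$, equal to $1$ on $[\log r_N+1,\log r_0-1]$, with bounded derivatives. Put
\[
\mu=d-1-\gamma,\qquad\kappa=\gamma-\frac{d+1}3,\qquad Q(\tau)=\chi(\tau)(\cos\tau+\kappa\sin\tau),
\]
\[
\zeta=r^\mu\,k\,Q,\qquad z=r^{2-d}(\zeta_r\,e_s-\zeta_s\,e_r).
\]
The field $z$ is smooth on $\bar\Omega$ and divergence free. It is tangent to $\partial\Omega$, because $\zeta$ vanishes there. Its flow $\bg_\theta$ therefore preserves $\Omega$ and $da$. Its components are
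\[
z\cdot e_s=r^{-\gamma}\big[(1-s^2)(\mu Q+Q')+O(r)\big],\qquad z\cdot e_r=r^{1-\gamma}\big[2sQ+O(r)\big].
\]
It follows that
\begin{equation}\label{Hz}
D^2\Phi\,z=\frac{B(s,\tau)}{r}\,e_r+O(1),
\end{equation}
where
\[
B=(1-s^2)(\mu Q+Q')\,S_s+2sQ\,\big((\gamma-1)S+S_\tau\big).
\]
Where $\chi=1$, the function $B$ is $2\pi$-periodic in $\tau$, with mean value
\[
\frac\delta2\Big[(1-s^2)(\mu+\kappa)+2s^2(\gamma-1-\kappa)\Big]=\frac{\delta(d-2)}{3}=:b .
\]
Our choice of $\kappa$ makes this mean independent of $s$. It is positive because $d\ge3$.

{\it The perturbation.} Define $u_N=-\int_{-\infty}^\tau B(s,\tau')\,d\tau'$. This function is smooth and vanishes for $r\le r_N$. Since $B-b$, $B_s$ and $B_{ss}$ have mean zero over a period,
\[
u_N=-b\min\{(\tau-\log r_N)^+,N\}+O(1),\qquad\partial_su_N=O(1),\qquad D^2u_N=\Lambda\,O(1)\,\Lambda .
\]
Also $\partial_ru_N=-B/r$, so (\ref{Hz}) gives $\nabla u_N+D^2\Phi\,z=O(1)$. Finally $|D^2u_N\,z|\le Cr_N^{-1-\gamma}$.

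Let $t_N=r_N^{1+\gamma}$ and $0\le\theta\le t_N$. For $N$ large, the Hessian of $\Phi+\theta u_N$ lies between $\frac12D^2\Phi$ and $2D^2\Phi$. Thus $\Phi+\theta u_N$ is convex, and its gradient is bounded and injective off the axis. The image measure has a density between two positive constants on the open image of $\Omega\cap\{r>0\}$. The map $\bx_N(\theta)=\nabla(\Phi+\theta u_N)\circ\bg_\theta$ satisfies
\[
\partial_\theta\bx_N=\big(\nabla u_N+D^2\Phi\,z+\theta\,D^2u_N\,z\big)\circ\bg_\theta=O(1).
\]
Since $\log r$ is integrable, $\bar u_N=-bN+O(1)$. So $u_N-\bar u_N\ge bN/2$ on $\{r\le r_N\}$, a set of measure at least $ce^{-(d-1)N}$. Consequently
\begin{equation}\label{big}
\|u_N-\bar u_N\|_p\ge cN\qquad\text{for }N\le p\le\infty .
\end{equation}

{\it The curve.} For $N$ large and $t\in[t_{N+1},t_N]$, let $\theta(t)$ be the distance from $t$ to the ends of this interval, and let $\bx(t)=\bx_N(\theta(t))$. For all other $t$ let $\bx(t)=\nabla\Phi$. Then (\ref{H}) holds, and on $[t_{N+1},t_N]$
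\[
\Phi(t)-\Phi(0)=\theta(t)\,(u_N-\bar u_N).
\]
At the midpoint $\theta(t)\ge t/4$, and $N$ is comparable to $\log(1/t)$. So (\ref{big}) with $p=\infty$ gives the first lower bound in point 1. The second follows from (\ref{big}) with $N=\lfloor p\rfloor$ for large $p$, and then for all $p$ after decreasing $c$. \qed

\noindent{\bf Example 2:} no Lipschitz bound when $d\ge3$ and $p<2$.

On $\Omega=(-1,1)^d$, for small $\theta>0$ and $0\le c\le\theta$, let
\[
\Phi_0=\max\{|x_2|+\theta x_1+c,\ \ |x_3|-\theta x_1-c,\ \ 4\theta+\theta x_1\}.
\]
The third term is the largest on the thin set $\{|x_2|<a_2,\ |x_3|<a_3\}$, where $a_2=4\theta-c$ and $a_3=4\theta+2\theta x_1+c$. This set has measure $O(\theta^2)$.

For fixed $x_1$, consider the two parts of the square $0<x_2,x_3<1$ where the first and the second terms are the largest. The difference of their areas is $(a_3-a_2)(2-\max\{a_2,a_3\})$, and its integral in $x_1$ is
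\[
4c\,(2-4\theta+c)-\frac{4(\theta+c)^3}{3\theta}.
\]
We choose $c=\theta^2/6+O(\theta^3)$ so that this vanishes. The four atoms $\theta e_1\pm e_2$ and $-\theta e_1\pm e_3$ of $\rho_0=\nabla\Phi_0\#da$ then have equal masses.

Let $\Phi_1(x)=\Phi_0(-x_1,x_3,x_2,x_4,\dots,x_d)$, which has the same mean as $\Phi_0$. This symmetry permutes the four atoms and sends the fifth one from $\theta e_1$ to $-\theta e_1$. Hence $W_p(\rho_0,\rho_1)\le C\theta^{1+2/p}$. But $\Phi_0-\Phi_1=2c$ on $\{|x_2|>|x_3|+7\theta\}$, so $\|\Phi_1-\Phi_0\|_p\ge\theta^2/C$. For $p<2$ the ratio tends to infinity as $\theta\to0$. \qed

\noindent{\bf Example 3:} no Lipschitz bound when $d=2$ and $p=1$.

Let $\Omega=(-1,1)\times(0,4)$. For $k\in\mathbb Z$ consider the affine function
\[
\varphi_k=2^{-k}x_2-4^{-k}\big(1+(-1)^kx_1\big),\qquad y_k=\nabla\varphi_k .
\]
With $\mathcal S(x)=(-x_1,x_2/2)$ we have $\varphi_{k+1}\circ\mathcal S=\varphi_k/4$. At the point $(\frac15,2)$ the largest of the $\varphi_k$ are those with $k=-1,0,1$, and at $(-1,0)$ they are those with $k$ even. It follows that $\varphi_0$ is the largest exactly on the quadrilateral $\mathcal Q$ with vertices
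\[
(-1,0),\quad(-\tfrac15,1),\quad(\tfrac15,2),\quad(-\tfrac15,4).
\]
Along its successive sides, $\varphi_0$ agrees with $\varphi_2,\varphi_1,\varphi_{-1},\varphi_{-2}$.

Let $\Phi=\max_{0\le k\le N}\varphi_k$, with cells $C_k=\{\Phi=\varphi_k\}\cap\bar\Omega$. Each $C_k$ contains $\mathcal S^k\mathcal Q$, with equality for $2\le k\le N-2$. The cells $C_2,C_3$ join the two lower corners of $\Omega$ and separate $C_0\cup C_1$ from the later cells. So $C_j$ and $C_k$ share an edge $\Gamma_{jk}$ only if $|j-k|\le2$. Except at the lower corners, the vertical sides of $\Omega$ meet only $C_0$ and $C_1$.

Let $m_{jk}$ be the midpoint of $\Gamma_{jk}$ and let $\kappa_{jk}=|\Gamma_{jk}|/|y_j-y_k|$, with $\kappa_{jk}=0$ if there is no common edge. The areas of the cells are $C^1$ functions of the coefficients of the $\varphi_k$. If each $\varphi_k$ varies at the rate $u_k$, an affine function, then $|C_k|$ varies at the rate $\sum_j\kappa_{jk}(u_k-u_j)(m_{jk})$. For constant $u_k$ this is the Laplacian of a connected graph.

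By the implicit function theorem, we can therefore add $tx_1$ to $\varphi_N$, and constants $c_k(t)$ to all the $\varphi_k$, so that the areas do not change and the maximum $\Phi(t)$ has mean zero. Only the atom $y_N$ moves, so
\[
W_1(\rho(t),\rho(0))\le|t|\,|C_N|/|\Omega| .
\]
The derivative $u=\dt\Phi(0)$ is equal to $u_k=c_k'(0)$ on $C_k$ for $k<N$, and to $u_N=c_N'(0)+x_1$ on $C_N$. We multiply the equations $\sum_j\kappa_{jk}(u_k-u_j)(m_{jk})=0$ by numbers $g_k$ and sum over $k$. This gives
\begin{equation}\label{disc}
\sum_kc_k'(0)f_k=\sum_j\kappa_{jN}(g_j-g_N)\,m_{jN}\cdot e_1,\qquad f_k=\sum_j\kappa_{jk}(g_k-g_j).
\end{equation}

Choose $g_k=\lambda_k\,y_k\cdot e_1$, with $\lambda_k=\min\{(k-4)^+,N-8\}$. The outer unit normal $n$ of $C_k$ on $\Gamma_{jk}$ is $(y_j-y_k)/|y_j-y_k|$, and $n\cdot e_1=0$ on the horizontal sides of $\Omega$. So the right-hand side of (\ref{disc}) is
\[
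(N-8)\int_{\partial C_N}x_1\,n\cdot e_1=(N-8)|C_N| .
\]
In the same way $\sum_j\kappa_{jk}(y_j-y_k)\cdot e_1=0$ for $k\ge2$. Since $\lambda_0=\lambda_1=0$, we get for all $k$
\[
f_k=\sum_j\kappa_{jk}(\lambda_k-\lambda_j)\,y_j\cdot e_1 .
\]
Thus $f_N=0$, and $|f_k|\le C\,2^k4^{-k}\le C'|C_k|$. Now (\ref{disc}) gives $(N-8)|C_N|\le C\|u\|_1$. For small $t$, the ratio $\|\Phi(t)-\Phi(0)\|_1/W_1(\rho(t),\rho(0))$ is therefore at least $(N-8)/C$, and $N$ is arbitrary. \qed

\section{Application: the semi-geostrophic equations}
In dual variables the semi-geostrophic system \cite{BB} reads
\[
\dt\rho+\nabla\cdot(\rho v)=0,\qquad v=(\nabla\Psi-y)^\perp,
\]
where $(v_1,v_2,v_3)^\perp=(-v_2,v_1,0)$ and $\Phi(t)=\Psi(t)^*$ is the potential of $\rho(t)$. The same system is considered in the plane. Up to a fixed quadratic term, $\Phi$ is the pressure. The H\"older estimates of \cite{Lo,Le,CGLWZ} on $\dt\Phi$ require a periodic density that is bounded above and below. The next result allows vacuum and unbounded densities.

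\begin{theo}
Let $\rho(t)\in L^1$, $t\in I$, be a weakly continuous weak solution, either on $\mathbb T^3$, or with $\Omega\subset\R^3$ bounded and convex and $\rho(t)$ supported in a fixed ball. Then $\dt\Phi$ is exponentially integrable, uniformly in time, and $\Phi,\Psi$ are log-Lipschitz in time for the uniform norm. For the planar system in a bounded convex domain, with $\rho(t)$ supported in a fixed ball, $\dt\Phi$ and $\dt\Psi$ are bounded.
\end{theo}
\pf In each case $|v|\le L$ on the support of $\rho$, for some constant $L$. By \cite[Theorem 8.3.1]{AGS}, $W_p(\rho(t),\rho(s))\le L|t-s|$ for all $1<p<\infty$, hence also for $p=\infty$. This bound and the bound on the supports are the only consequences of (\ref{H}) used in the proofs of Theorems \ref{main1}, \ref{main2} and \ref{mainper}. \qed

\end{document}
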